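\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The Erd\H{o}s-Szekeres conjecture holds up to a quasi-polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $ES(n)$ be the least $N$ such that any $N$ points in the plane, no three on a line, include the vertices of a convex $n$-gon. Erd\H{o}s and Szekeres conjectured that $ES(n)=2^{n-2}+1$ and showed that it is no smaller. The best upper bound so far, due to Hu, Shao and Shen, is $2^{n+O(n^{1/3})}$. We prove that
$$ES(n)\le 2^{n+O(\log^2 n)}.$$
\end{abstract}

\section{Introduction}

For $n\ge3$, let $ES(n)$ be the smallest integer such that any $ES(n)$ points in the plane, no three on a line, include $n$ points in convex position. Answering a question of Klein, Erd\H{o}s and Szekeres \cite{ES35} showed in 1935 that this number is at most $\binom{2n-4}{n-2}+1$. They conjectured that it equals $2^{n-2}+1$, and later proved the matching lower bound \cite{ES61}.

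For eighty years the upper bound improved only by a constant factor, through the work of Chung and Graham \cite{CG}, Kleitman and Pachter \cite{KP}, T\'oth and Valtr \cite{TV}, Vlachos \cite{V}, and Norin and Yuditsky \cite{NY}. The strongest result of this kind is the bound of Mojarrad and Vlachos \cite{MV},
$$ES(n)\le\binom{2n-5}{n-2}-\binom{2n-8}{n-3}+2 .$$
In 2016, Suk \cite{S} determined the exponential rate by proving $ES(n)\le 2^{n+O(n^{2/3}\log n)}$. Holmsen, Mojarrad, Pach and Tardos \cite{HMPT} lowered the error term in the exponent to $O(\sqrt{n\log n})$. Very recently, Hu, Shao and Shen \cite{HSS} obtained
\begin{equation}\label{hss}
ES(n)\le 2^{n+O(n^{1/3})}.
\end{equation}

We replace the power of $n$ in the error term by the square of a logarithm.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $n\ge3$,
$$ES(n)\le 2^{n+C\log^2 n}.$$
\end{theorem}

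Thus the conjectured value is correct up to a factor $n^{O(\log n)}$. The conjecture itself remains open, and our argument does not reduce this factor to a polynomial.

Section 2 labels the points of a set by lattice paths. Encodings of this type occur in \cite{MS,NY,BB}. Our labelings abstract the version used in \cite{HSS}. Lemma \ref{join} is a variant of the geometric reduction theorem of that paper, and the plan of repeatedly shortening the paths is also found there. Section 3 introduces the main new tool, the \emph{barrier function}. With it we cut a labeled set into pieces that admit shorter labelings, in such a way that points with similar paths occupy few pieces (Theorem \ref{partition}). Section 4 iterates this result and proves Theorem \ref{main}. No earlier bound on $ES(n)$ is assumed.

\section{Preliminary results}

All point sets are finite, with no three points on a line and no two on a vertical line. The last condition can be arranged by a rotation. We write $p<q$ if $p$ lies to the left of $q$, and $\sigma(p,q)$ for the slope of the line $pq$. A set is \emph{$n$-free} if it has no $n$ points in convex position. Logarithms are to base $2$, implied constants are absolute, and $\|\cdot\|$ is the maximum norm.

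\begin{definition}[Cups and caps]
Points $p_0<\dots<p_k$ form a \emph{cup of length $k$} if the slopes $\sigma(p_{i-1},p_i)$ increase, and a \emph{cap of length $k$} if they decrease. A single point is both a cup and a cap of length $0$.
\end{definition}

If a cup and a cap have the same two distinct endpoints, then their union is in convex position, and its size is the sum of their lengths.

\begin{definition}[Path]
A \emph{path of length $m$} is a function $\pi:\{0,\dots,m\}\to\mathbb Z$ with $\pi(0)=0$ whose \emph{steps} $\pi(t+1)-\pi(t)$ are all $0$ or $1$. Its \emph{vertex at time $t$} is $(\pi(t),t-\pi(t))$. We order $\mathbb Z^2$ coordinatewise, so the vertices of a path form a chain.
\end{definition}

\begin{definition}[Labeling]
An \emph{$(a,b)$-labeling} of a set $S$ assigns to each $p\in S$ a path $\pi_p$ with last vertex $(a,b)$ and a nondecreasing surjection $t_p:\mathbb R\to\{0,\dots,a+b\}$. The vertex of $\pi_p$ at time $t_p(\theta)$ is the \emph{position} of $p$ at slope $\theta$, written $(f_p(\theta),g_p(\theta))$. We require that
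\begin{equation}\label{edge}
f_p(\theta)<f_q(\theta)\quad\text{and}\quad g_p(\theta)>g_q(\theta)\qquad\text{if } p<q \text{ and }\theta=\sigma(p,q).
\end{equation}
The \emph{length} of the labeling is $a+b$.
\end{definition}

By \eqref{edge}, the positions of $p$ and $q$ at slope $\sigma(p,q)$ are incomparable. In particular, distinct points have distinct paths. A labeling of $S$ restricts to a labeling of any subset.

\begin{lemma}\label{build}
Suppose that nondecreasing functions $f_p:\mathbb R\to\{0,\dots,a\}$ and $g_p:\mathbb R\to\{0,\dots,b\}$, for $p\in S$, satisfy \eqref{edge}. Then $S$ has an $(a,b)$-labeling in which every point $(f_p(\theta),g_p(\theta))$ is a vertex of $\pi_p$.
\end{lemma}
\begin{proof}
For fixed $p$ these points form a chain, which we extend to a path ending at $(a,b)$. Put $t_p=f_p+g_p$ at the finitely many slopes $\sigma(p,q)$, and extend $t_p$ to a nondecreasing surjection.
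\end{proof}

\begin{lemma}\label{chain}
Let $p_0<\dots<p_k$ be points of a labeled set, and suppose that all slopes $\sigma(p_{i-1},p_i)$ lie in an interval $[\theta,\theta']$.
\begin{itemize}
\item[1.] If the points form a cup, then $k\le f_{p_k}(\theta')-f_{p_0}(\theta)$.
\item[2.] If they form a cap, then $k\le g_{p_0}(\theta')-g_{p_k}(\theta)$.
\end{itemize}
\end{lemma}
\begin{proof}
Traverse the edges in order of increasing slope. The value of $f$ for a cup, or of $g$ for a cap, rises along each edge by \eqref{edge}. By monotonicity, it does not fall at a point.
\end{proof}

Hence an $(a,b)$-labeled set has no cup longer than $a$ and no cap longer than $b$. The converse gives the classical theorem on cups and caps.

\begin{theorem}[Erd\H{o}s and Szekeres \cite{ES35}]\label{cupcap}
If $S$ has no cup longer than $a$ and no cap longer than $b$, then $S$ has an $(a,b)$-labeling. Consequently $|S|\le\binom{a+b}{a}$.
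\end{theorem}
\begin{proof}
Consider only cups and caps in $S$ whose slopes are all at most $\theta$. Let $c_p(\theta)$ be the greatest length of such a cup with right endpoint $p$, and $c'_p(\theta)$ the greatest length of such a cap with left endpoint $p$. If $p<q$ and $\theta=\sigma(p,q)$, then the edge $pq$ extends both the cup defining $c_p(\theta)$ and the cap defining $c'_q(\theta)$. So Lemma \ref{build} applies with $f=c$ and $g=c'$.
\end{proof}

\begin{definition}[Short and reducible sets]
A subset of an $(a,b)$-labeled set is \emph{$d$-short} if it has no cup longer than $a-d$, or it has no cap longer than $b-d$. It is \emph{$d$-reducible} if it is the union of two $d$-short sets.
\end{definition}

Both properties pass to subsets and hold for the empty set.

\begin{lemma}[cf.\ \cite{HSS}]\label{join}
Let $S$ be an $n$-free set with an $(a,b)$-labeling, where $a+b\ge n+4d+2e$. Let $U,V\subset S$, with $U$ entirely to the left of $V$. Suppose that for all $u\in U$ and $v\in V$, the positions of $u$ and $v$ at slope $\sigma(u,v)$ differ by at most $e$ in each coordinate. Then $U$ or $V$ is $d$-reducible.
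\end{lemma}
\begin{proof}
Suppose that neither is. The points that are not left endpoints of a cup in $U$ longer than $a-d$ form a $d$-short subset of $U$, and similarly for caps. So some $p\in U$ is the left endpoint both of a cup in $U$ longer than $a-d$ and of a cap in $U$ longer than $b-d$. In the same way, some $q\in V$ is the right endpoint of such a cup and such a cap in $V$.

The lower convex hull of the two cups has an edge $uv$ with $u\in U$ and $v\in V$. Let $\theta$ be its slope. All other points of the two cups lie above the line $uv$. Hence the first cup up to $u$, the edge $uv$, and the second cup from $v$ onwards form a cup from $p$ to $q$. The omitted part of the first cup starts at $u$ and has slopes above $\theta$. The omitted part of the second ends at $v$ and has slopes below $\theta$. By Lemma \ref{chain}, their total length is at most $a-f_u(\theta)+f_v(\theta)\le a+e$. So the new cup has length at least $a-2d-e$.

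Join the caps in the same way along an edge $u'v'$ of their upper hull, of slope $\theta'$. The omitted length is at most $g_{u'}(\theta')+b-g_{v'}(\theta')\le b+e$, so we get a cap from $p$ to $q$ of length at least $b-2d-e$. Together they give at least $n$ points in convex position, a contradiction.
\end{proof}

\begin{definition}[Multiplicity]
Suppose that each point $p$ of a set carries a function $\nu_p:\{0,\dots,m\}\to\mathbb Z$. A subset is \emph{$r$-close} if $\|\nu_p-\nu_q\|\le r$ for any two of its points. The \emph{$r$-multiplicity} of a partition, with respect to these functions, is the largest number of parts met by an $r$-close subset.
\end{definition}

The next lemma lets nearby points make almost the same choice. Its proof uses the binary structure of the integers twice, an idea familiar from deterministic coin tossing \cite{CV} and from private learning \cite{BNS}.

\begin{lemma}\label{choice}
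Suppose that each point $p$ of a finite set carries a function $\nu_p$ as above and a nonempty interval of integers $H_p\subset[1,2^m]$, and that $H_p\cap H_q\ne\emptyset$ whenever $\|\nu_p-\nu_q\|\le3r$. Then we can choose $\alpha_p\in H_p$ so that on every $r$-close set, $\alpha_p$ takes at most
$$\lambda=6(1+\log(m+1))$$
values.
\end{lemma}
\begin{proof}
A nonempty finite interval $H$ of positive integers has a unique element divisible by the highest power of $2$. Call it the \emph{top} of $H$, and write this power as $2^{v(H)}$. Two intersecting intervals with the same value of $v$ have the same top, because their union is an interval.

Let $H'_p\subset H_p$ be the intersection of all $H_q$ with $\|\nu_p-\nu_q\|\le r$. Let $Y$ be a nonempty $r$-close set. The intervals used to define the sets $H'_p$, $p\in Y$, intersect pairwise, so they have a common element $x$. In particular, every $H'_p$ is nonempty.

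Let $k_p$ be the top of the interval $[v(H'_p)+1,v(H_p)+1]\subset[1,m+1]$. For $p,q\in Y$ we have $H'_p\subset H_q$ and $H'_q\subset H_p$, so these new intervals intersect. Therefore $k_p$ takes at most $1+\log(m+1)$ values on $Y$.

The interval $H_p$ contains a multiple of $2^{k_p-1}$. Let $\alpha_p$ be one that is nearest to $H'_p$. Its distance from $H'_p$ is less than $2^{k_p-1}$. Since $H'_p$ contains no multiple of $2^{k_p}$, it follows that $|\alpha_p-x|<3\cdot2^{k_p-1}$ for $p\in Y$. This leaves at most six values of $\alpha_p$ for each value of $k_p$.
\end{proof}

We close the section with the idea of the proof. An $n$-free set has a labeling of length $2n$, and we would like to bring the length down to about $n$. Lemma \ref{join} makes progress when the paths are close to one another. In \cite{HSS} this is arranged by keeping a single family of close paths, and the points thrown away account for the error term in \eqref{hss}. We instead cut the set into many parts and give each part its own shorter labeling. The number of parts may be huge, but it does not enter the count. If the labelings have length $m$ and each path is used in at most $M$ parts, then there are at most $M2^m$ points. So we only need to control the multiplicity.

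\section{Properties of the barrier function}

The goal of this section is Theorem \ref{partition}. Throughout, $\rho$ is a positive integer and $S$ is an $n$-free set with an $(a,b)$-labeling of length
$$m=n+800\rho\le3n.$$
The words \emph{short} and \emph{reducible} mean $100\rho$-short and $100\rho$-reducible. We first deal with stretches on which a path is almost straight. As with the short intervals in \cite{HSS}, we record exactly where they begin.

\begin{definition}[Flat blocks]
Put $\ell=40\rho$. A \emph{block} is an interval $[c\ell,(c+1)\ell]\subset[0,m]$ with $c$ an integer. It is \emph{flat} for a path if at most $4\rho$ of its $\ell$ steps are $0$, or at most $4\rho$ of them are $1$. A path of length $m$ is \emph{exceptional} if it has at least $80$ flat blocks. The \emph{signature} of a path is the set of vertices at which its flat blocks begin.
\end{definition}

\begin{lemma}\label{exceptional}
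At most $(3n)^{80}2^{n-800\rho}$ paths of length $m$ are exceptional. The other paths have $n^{O(1)}$ different signatures.
\end{lemma}
\begin{proof}
The binary entropy of $1/10$ is less than $0.47$, so the steps of a flat block can be chosen in at most $2\cdot2^{0.47\ell}\le2^{\ell/2}$ ways. Hence at most $m^{80}2^{m-40\ell}$ paths are exceptional. The signature of any other path consists of fewer than $80$ points of $\{0,\dots,m\}^2$.
\end{proof}

From here until Theorem \ref{partition}, we assume that all paths $\pi_p$ have the same signature. We put $N=|S|$, so $N\le2^m$. For points $u,v\in S$, let $t^-(u,v)\le t^+(u,v)$ be the two numbers $t_u(\sigma(u,v))$ and $t_v(\sigma(u,v))$.

\begin{lemma}\label{sync}
Let $U,V\subset S$, with $U$ entirely to the left of $V$. Let $0\le t\le m$ and $|x-x'|\le4\rho$. Suppose that for all $u\in U$ and $v\in V$,
$$\pi_u(t)=x,\qquad \pi_v(t)=x',\qquad t^-(u,v)\le t\le t^+(u,v).$$
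Then $U$ or $V$ is reducible.
\end{lemma}
\begin{proof}
Fix $u\in U$ and $v\in V$. Let $z^-$ and $z^+$ be their positions at slope $\sigma(u,v)$, named so that $z^\pm$ has time $t^\pm=t^\pm(u,v)$. We can go from $z^-$ to $z^+$ by following one path during $[t^-,t]$, jumping to the other, and following it during $[t,t^+]$. The jump changes each coordinate by at most $4\rho$.

Suppose that $t^+-t^-\ge4\ell$. Then one of these two time intervals contains a block.

\medskip\noindent\textbf{Case a:} \emph{The block is flat for one of the two paths.} The signatures agree, so the paths have a common vertex at the beginning of the block. Hence $z^-\le z^+$.

\medskip\noindent\textbf{Case b:} \emph{The block is flat for neither path.} Both coordinates grow by more than $4\rho$ in the block, which outweighs the jump. Again $z^-\le z^+$.

\medskip Both cases contradict \eqref{edge}. So $t^+-t^-<4\ell$, and $z^-,z^+$ differ by at most $4\ell+4\rho\le200\rho$ in each coordinate. Now apply Lemma \ref{join} with $d=100\rho$ and $e=200\rho$.
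\end{proof}

\begin{definition}[Walls and ranks]
A \emph{wall} is a vertical line that misses $S$. It splits $S$ into a left \emph{side} and a right \emph{side}. Fix a wall and a time $1\le t\le m$. Through each $p\in S$ draw a line whose slope is greater than every $\sigma(p,q)$ with $t_p(\sigma(p,q))<t$, and smaller than every other $\sigma(p,q)$. Order $S$ by the heights at which these lines meet the wall, breaking ties arbitrarily. The \emph{rank} $y_p(t)\in\{1,\dots,N\}$ is the place of $p$ in this order, counted from the bottom if $p$ is on the left side and from the top if $p$ is on the right side. We also put $y_p(0)=0$ and $y_p(m+1)=N$.
\end{definition}

\begin{lemma}\label{rank}
Let $u$ be on the left side and $v$ on the right side, and let $0\le t\le m+1$.
\begin{itemize}
\item[1.] If $y_u(t)+y_v(t)\le N$, then $t^+(u,v)\ge t$.
\item[2.] If $y_u(t)+y_v(t)>N$, then $t^-(u,v)<t$.
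\end{itemize}
\end{lemma}
\begin{proof}
This is clear for $t=0$ and $t=m+1$. Otherwise, $u$ is below $v$ in the order exactly when $y_u(t)+y_v(t)\le N$. If $t^+(u,v)<t$, then the lines drawn through $u$ and $v$ both have slope greater than $\sigma(u,v)$. The first then meets the wall above the segment $uv$ and the second below it, so $u$ is above $v$ in the order. If $t^-(u,v)\ge t$, the same reasoning puts $u$ below $v$.
\end{proof}

\begin{definition}[Barrier function]
Let $A$ be one side of a wall. For $0\le t\le m$, $x\in\mathbb Z$ and $\alpha,\beta\in\{0,\dots,N\}$, put
$$A(t,x,\alpha,\beta)=\{p\in A:\ \pi_p(t)=x,\ y_p(t)\le\alpha,\ y_p(t+1)>\beta\}.$$
Let $\beta(t,x,\alpha)$ be the least $\beta$ for which this set is reducible. It exists because the set is empty for $\beta=N$. Given a function $\nu:\{0,\dots,m\}\to\mathbb Z$ and a \emph{margin} $\mu\ge0$, the \emph{barrier function} $\Gamma_{t_0,t}=\Gamma_{t_0,t}(\alpha,\nu,\mu)$ of $A$ is defined for $0\le t_0\le t\le m+1$ by
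$$\Gamma_{t_0,t_0}=\alpha,\qquad \Gamma_{t_0,t+1}=\max\{\beta(t,x,\Gamma_{t_0,t}):\ |x-\nu(t)|\le\mu\}.$$
\end{definition}

Thus the barrier is kept as low as possible, subject to one condition. For each $x$ near $\nu(t)$, the points with $\pi_p(t)=x$ that cross it at time $t$ must form a reducible set.

\begin{lemma}[Monotonicity]\label{mono}
If $\alpha\le\alpha'$ and $\mu+\|\nu-\nu'\|\le\mu'$, then
$$\Gamma_{t_0,t}(\alpha,\nu,\mu)\le\Gamma_{t_0,t}(\alpha',\nu',\mu').$$
\end{lemma}
\begin{proof}
Subsets of reducible sets are reducible, so $\beta(t,x,\alpha)$ is nondecreasing in $\alpha$. Also, $|x-\nu(t)|\le\mu$ implies $|x-\nu'(t)|\le\mu'$. The claim follows by induction on $t$.
\end{proof}

\begin{theorem}\label{twosides}
Let $\Gamma$ and $\Gamma'$ be the barrier functions of the two sides $A$ and $A'$ of a wall. For every $\nu$,
$$\Gamma_{0,m+1}(0,\nu,2\rho)+\Gamma'_{0,m+1}(0,\nu,2\rho)\le N.$$
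\end{theorem}
\begin{proof}
Write $\gamma_t=\Gamma_{0,t}(0,\nu,2\rho)$ and $\gamma'_t=\Gamma'_{0,t}(0,\nu,2\rho)$. If the claim fails, then for some $t$ we have $\gamma_t+\gamma'_t\le N<\gamma_{t+1}+\gamma'_{t+1}$. Both $\gamma_{t+1}$ and $\gamma'_{t+1}$ are then positive. By the definition of the barrier, there are $x,x'$ within $2\rho$ of $\nu(t)$ such that neither of the sets
$$U=A(t,x,\gamma_t,\gamma_{t+1}-1),\qquad V=A'(t,x',\gamma'_t,\gamma'_{t+1}-1)$$
is reducible. For $u\in U$ and $v\in V$ we have
$$y_u(t)+y_v(t)\le N<y_u(t+1)+y_v(t+1).$$
Lemma \ref{rank} gives $t^-(u,v)\le t\le t^+(u,v)$, and this contradicts Lemma \ref{sync}.
\end{proof}

Now fix an integer $r\ge0$. Suppose that each $p\in S$ has a \emph{guide}, that is, a function $\nu_p:\{0,\dots,m\}\to\mathbb Z$ with $\|\nu_p-\pi_p\|\le\rho$. For the rest of the section, multiplicities refer to the guides, and $\lambda$ is as in Lemma \ref{choice}.

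Each point has its own barrier, determined by its guide. The next theorem locates the time at which the point crosses it. Each step of the search costs either some margin or a factor $\lambda$ in the multiplicity, but never both.

\begin{theorem}\label{search}
Let $i,j\ge0$ be integers, let $0\le t_0<t_1\le m+1$ with $t_1-t_0\le\binom{i+j}{i}$, and let $\alpha\in\{0,\dots,N\}$. Let $X$ be a subset of one side of a wall such that every $p\in X$ satisfies
$$y_p(t_0)\le\alpha\quad\text{and}\quad y_p(t_1)>\Gamma_{t_0,t_1}(\alpha,\nu_p,\rho+3ir).$$
Then $X$ has a partition into reducible sets with $r$-multiplicity at most $(t_1-t_0)(m+1)\lambda^j$.
\end{theorem}
\begin{proof}
We use induction on $t_1-t_0$. If $t_1=t_0+1$, split $X$ into at most $m+1$ classes according to $x=\pi_p(t_0)$. Since $|x-\nu_p(t_0)|\le\rho$, the class of $x$ lies in the reducible set $A(t_0,x,\alpha,\beta(t_0,x,\alpha))$.

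If $t_1-t_0\ge2$, then $i,j\ge1$. By Pascal's identity there is a time $t$ with
$$1\le t-t_0\le\binom{i+j-1}{i-1},\qquad 1\le t_1-t\le\binom{i+j-1}{i}.$$
We divide the points of $X$ into two kinds.

\medskip\noindent\textbf{Case a:} $y_p(t)>\Gamma_{t_0,t}(\alpha,\nu_p,\rho+3(i-1)r)$. Apply the induction hypothesis to these points, on $[t_0,t]$ and with parameters $(i-1,j)$. The resulting multiplicity is at most $(t-t_0)(m+1)\lambda^j$.

\medskip\noindent\textbf{Case b:} $y_p(t)\le\Gamma_{t_0,t}(\alpha,\nu_p,\rho+3(i-1)r)$. For these points consider the intervals of integers
$$H_p=[\,y_p(t),\ \Gamma_{t_0,t}(\alpha,\nu_p,\rho+3ir)\,]\subset[1,N].$$
If $\|\nu_p-\nu_q\|\le3r$, then by Lemma \ref{mono} the left end of $H_p$ is at most the right end of $H_q$, and vice versa. So the intervals are nonempty and satisfy the hypothesis of Lemma \ref{choice}. Choose $\alpha_p\in H_p$ by that lemma. Then $y_p(t)\le\alpha_p$, and Lemma \ref{mono} and the recursive definition of $\Gamma$ give
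$$\Gamma_{t,t_1}(\alpha_p,\nu_p,\rho+3ir)\le\Gamma_{t_0,t_1}(\alpha,\nu_p,\rho+3ir)<y_p(t_1).$$
Group the points by the value of $\alpha_p$. Apply the induction hypothesis to each group, on $[t,t_1]$ and with parameters $(i,j-1)$. An $r$-close set meets at most $\lambda$ groups, so the multiplicity is at most $\lambda(t_1-t)(m+1)\lambda^{j-1}$.

\medskip Adding the two bounds proves the theorem.
\end{proof}

We now drop the assumption on signatures and combine Theorems \ref{twosides} and \ref{search}.

\begin{theorem}\label{partition}
Let $S$ be an $n$-free set with a labeling of length $m=n+800\rho\le3n$ in which no path is exceptional. Let $\nu_p$, $p\in S$, be guides, and let $i,j,r\ge0$ be integers with
$$\binom{i+j}{i}\ge m+1,\qquad(3i+1)r\le\rho.$$
Then $S$ has a partition into $100\rho$-short sets whose $r$-multiplicity with respect to the guides is at most $n^{O(1)}\lambda^j$.
\end{theorem}
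\begin{proof}
By Lemma \ref{exceptional}, we may treat each signature separately at the cost of a factor $n^{O(1)}$. At the cost of a factor $2$, it suffices to find a partition into reducible sets.

Say that a wall \emph{catches} $p$ if the barrier function of the side containing $p$ satisfies
$$\Gamma_{0,m+1}(0,\nu_p,\rho+3ir)<N.$$
If $p,q$ lie on opposite sides of a wall and $\|\nu_p-\nu_q\|\le r$, then the wall catches at least one of them. This follows from Theorem \ref{twosides} with $\nu=\nu_p$ and Lemma \ref{mono}, since $\rho+3ir+r\le2\rho$.

Halve $S$ by a wall, halve each half by another wall, and continue down to single points. This gives a binary tree of depth at most $m$. The sides and ranks of each wall are still taken in the whole of $S$. Let each point descend from the root towards its own leaf and stop at the first wall that catches it.

Since $y_p(0)=0$ and $y_p(m+1)=N$, Theorem \ref{search} applies to the points that stop on a given side of a given wall. It partitions them into reducible sets with $r$-multiplicity at most $(m+1)^2\lambda^j$. A point that reaches its leaf forms a part by itself. This part is short because $\max(a,b)\ge100\rho$.

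Two points of an $r$-close set cannot pass the same node and continue to different children. So all nodes visited by such a set lie on one branch of the tree, and the set meets at most $2m(m+1)^2\lambda^j+1$ parts.
\end{proof}

\section{Back to convex polygons}

It suffices to prove Theorem \ref{main} for sufficiently large $n$. Put
$$L=\lceil\log n\rceil,\qquad I=\lceil4L/\log L\rceil,\qquad J=I\lceil\sqrt L\,\rceil,\qquad K=800(3I+1).$$
Then $K=\Theta(L/\log L)$ and $\binom{I+J}{I}\ge L^{I/2}\ge n^2\ge3n+1$. Since $\lambda=O(L)$, Theorem \ref{partition} with $(i,j)=(I,J)$ or $(i,j)=(J,I)$ gives multiplicity
\begin{equation}\label{two}
2^{O(L^{3/2})}\ \text{ if }(3I+1)r\le\rho,\qquad\quad 2^{O(L)}\ \text{ if }(3J+1)r\le\rho.
\end{equation}

\begin{definition}[Atlas]
An \emph{atlas of length $m$} on a set is a partition of the set together with a labeling of length $m$ of each part. Its \emph{$r$-multiplicity} is that of the partition with respect to the paths $\pi_p$.
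\end{definition}

In an atlas of $r$-multiplicity at most $M$, each path belongs to at most $M$ points. The next lemma relabels a short set while keeping track of the old paths.

\begin{lemma}\label{shorten}
Let $k,w$ be positive integers, and let $T$ be a $kw$-short subset of a set with a labeling of length $m$. We can give each point of $T$ a \emph{code}, from a list of at most $2(m+1)^{2k}$ codes depending only on $m$ and $k$, so that the following hold.
\begin{itemize}
\item[1.] The points of $T$ with a given code have a labeling of length $m-kw$. Denote its paths by $\pi'_p$.
\item[2.] If $p$ and $q$ receive the same code, in one application of the lemma or in two applications with the same $m,k,w$, then
$$\|\pi_p-\pi_q\|\le\|\pi'_p-\pi'_q\|+w.$$
\end{itemize}
\end{lemma}
\begin{proof}
Let the labeling be an $(a,b)$-labeling, and define $c_p,c'_p$ within $T$ as in the proof of Theorem \ref{cupcap}. We assume that $T$ has no cup longer than $a-kw$, so that $c_p\le a-kw$. For caps, exchange the two coordinates and use $c'_p$ in place of $c_p$.

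Fix $p\in T$. For $1\le h\le k$, choose $\theta_h$ with
$$f_p(\theta_h)-c_p(\theta_h)\ge hw$$
so that $\tau_h=t_p(\theta_h)$ is as small as possible. Such slopes exist because $f_p$ takes the value $a$, and we have $\tau_1\le\dots\le\tau_k$. The code of $p$ records that we are in the cup case and lists the vertices of $\pi_p$ at times $\tau_1,\dots,\tau_k$. In particular, it determines these times.

Let $h_p(\theta)$ be the number of indices $h$ with $\tau_h\le t_p(\theta)$. Writing $h=h_p(\theta)$, put
$$f'_p(\theta)=\begin{cases}\min\{c_p(\theta),\,f_p(\theta)-hw\}&\text{if }h<k,\\ f_p(\theta)-kw&\text{if }h=k.\end{cases}$$
If $h<k$, then $f_p(\theta)-c_p(\theta)<(h+1)w$ by the minimality of $\tau_{h+1}$. So in both cases
\begin{equation}\label{drop}
hw\le f_p(\theta)-f'_p(\theta)<(h+1)w.
\end{equation}
If $h\ge1$, then $f_p(\theta)-hw\ge f_p(\theta_h)-hw\ge c_p(\theta_h)\ge0$. Hence $0\le f'_p\le a-kw$.

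The function $f'_p$ is clearly nondecreasing where $h_p$ is constant. If $h_p(\theta')<h=h_p(\theta)$, then $\theta'$ is smaller than both $\theta$ and $\theta_h$, and so
$$f'_p(\theta')\le c_p(\theta')\le\min\{c_p(\theta),c_p(\theta_h)\}\le f'_p(\theta).$$
Thus $f'_p$ is nondecreasing everywhere.

Let $p<q$ be points of $T$ with the same code, and let $\theta=\sigma(p,q)$. Then $h_p(\theta)=h_q(\theta)$, for otherwise a vertex listed in the code would lie between two incomparable positions. As $c_p(\theta)<c_q(\theta)$ and $f_p(\theta)<f_q(\theta)$, we get $f'_p(\theta)<f'_q(\theta)$. Lemma \ref{build}, applied to $f'$ and $g$, now gives the first statement.

For the second, fix a time $t$. Choose $\theta$ with $t_p(\theta)=t$, and put $h=h_p(\theta)$ and $t'=\min\{t-hw,m-kw\}$. These two numbers depend only on $t$ and the code. By \eqref{drop}, the vertex $(f'_p(\theta),g_p(\theta))$ of $\pi'_p$ has its time in $(t'-w,t']$. So the second coordinate of the vertex of $\pi'_p$ at time $t'$ exceeds that of the vertex of $\pi_p$ at time $t$ by a number in $[0,w)$. The same holds for $q$, and therefore
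$$|\pi_p(t)-\pi_q(t)|\le|\pi'_p(t')-\pi'_q(t')|+w.\qedhere$$
\end{proof}

\begin{theorem}\label{first}
Let $r\ge8$ be an integer with $n+Kr\le3n$, and put $r'=r-\lfloor r/8\rfloor$. Suppose that an $n$-free set has an atlas of length $n+Kr$ and $r$-multiplicity at most $M$. After deleting at most $M(3n)^{80}2^{n-Kr}$ points, it has an atlas of length $n+Kr'$ and $r'$-multiplicity at most $2^{O(KL)}M$.
\end{theorem}
\begin{proof}
Put $\rho=(3I+1)r$ and $w=\lfloor r/8\rfloor$, so that $800\rho=Kr$ and $100\rho\ge Kw$. Delete the points with exceptional paths. Lemma \ref{exceptional} bounds their number. Apply Theorem \ref{partition} to each part, with $\nu_p=\pi_p$. Then apply Lemma \ref{shorten}, with $k=K$, to each of the short sets obtained. The classes of points with the same short set and the same code form an atlas of length $n+Kr'$.

Let $Y$ be $r'$-close for the new paths, and split it according to the $2^{O(KL)}$ codes. Each piece is $r$-close for the old paths. It therefore meets at most $M$ old parts and, by \eqref{two}, at most $2^{O(L^{3/2})}$ short sets in each of them. Since $L^{3/2}=O(KL)$, the bound follows.
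\end{proof}

Note that $7r/8\le r'\le15r/16$. Iterating Theorem \ref{first} already gives the bound $2^{n+O(KL^2)}$, where most of the loss comes from the codes. To do better, we run this iteration only to obtain a reference path for each point. We then start again, with guides built from the reference paths.

Fix an $n$-free set $P$. By Theorem \ref{cupcap}, it has a labeling of any length at least $2n$, and this is an atlas with one part. Start with $r=\lceil n/K\rceil$ and apply Theorem \ref{first} until $r$ first takes a value $r^*\le2L^4$. Then $r^*\ge L^4$. There are $O(L)$ steps, so the multiplicity never exceeds $2^{O(KL^2)}\le2^{L^3}$, and each step deletes at most $2^n$ points.

We obtain a set $P^*\subset P$ with $|P\setminus P^*|=O(L2^n)$, and an atlas on $P^*$ of length $m^*=n+Kr^*$ and $r^*$-multiplicity at most $2^{L^3}$. Call it the \emph{reference atlas}, and denote its data by $\pi^*_p,t^*_p,f^*_p,g^*_p$. Put
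$$\Delta=2Kr^*,\qquad R=96\Delta,$$
so that $L^4\le\Delta\le L^5$.

\begin{definition}[Reference multiplicity and regular points]
Consider a second atlas, on a subset of $P^*$. Its \emph{reference multiplicity} is the $R$-multiplicity of its partition with respect to the paths $\pi^*_p$. For a point $p$ put
$$\delta_p(\theta)=\bigl(f_p(\theta)-f^*_p(\theta),\ g_p(\theta)-g^*_p(\theta)\bigr).$$
We call $p$ \emph{irregular} if, for some slopes $\varphi<\psi$, a coordinate of $\delta_p(\varphi)-\delta_p(\psi)$ is at least $\Delta$. Otherwise $p$ is \emph{regular}.
\end{definition}

The reference paths are almost as short as possible, and an irregular point would allow its reference path to be shortened much further. So such points are rare.

\begin{lemma}\label{regular}
An atlas on a subset of $P^*$, of length at most $3n$ and reference multiplicity at most $2^{L^3}$, has at most $2^n$ irregular points.
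\end{lemma}
\begin{proof}
For each irregular $p$, fix slopes $\varphi_p<\psi_p$ and a coordinate as in the definition. Classify these points by their parts in the two atlases, by this coordinate, and by their positions at $\varphi_p$ and $\psi_p$ in both atlases. With respect to the reference paths, this classification has $r^*$-multiplicity at most $2^{2L^3}n^{O(1)}$.

We claim that each class $T$ is $\Delta$-short in its reference labeling, which is an $(a^*,b^*)$-labeling, say. Suppose that the chosen coordinate is the first. The numbers
$$x=f_p(\varphi_p),\quad y=f_p(\psi_p),\quad x^*=f^*_p(\varphi_p),\quad y^*=f^*_p(\psi_p)$$
are the same for all $p\in T$, and $y^*-x^*\ge y-x+\Delta$.

Let $p,q\in T$ and $\theta=\sigma(p,q)$. Then $\theta\le\varphi_p$ if and only if $\theta\le\varphi_q$, since otherwise their common position at $\varphi_p$ and $\varphi_q$ would lie between their incomparable positions at $\theta$. The same holds for $\psi$. So a cup in $T$ consists of three consecutive portions, possibly empty. In the first, the slope of each edge is at most $\varphi$ at both of its ends. In the second it lies in $(\varphi,\psi]$ at both ends, and in the third it exceeds $\psi$ at both ends.

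Apply Lemma \ref{chain}, using the reference labeling for the first and third portions and the other labeling for the second. The cup has length at most
$$x^*+(y-x)+(a^*-y^*)\le a^*-\Delta.$$
For the second coordinate, the same argument applies to caps read from right to left. This proves the claim.

Apply Lemma \ref{shorten} to each class with its reference labeling, taking $k=2K$ and $w=r^*$. There are $2^{O(KL)}$ codes and $2^{n-Kr^*}$ possible new paths. The points with a given code and a given new path are $r^*$-close for the reference paths, and at most one of them lies in each class. So there are at most $2^{n-Kr^*+O(L^3)}\le2^n$ irregular points.
\end{proof}

For a regular point, either of its two paths can be recovered approximately from the other.

\begin{lemma}\label{profile}
Consider an atlas of length $m$ on a subset of $P^*$, where $n\le m\le3n$, and let $w\ge2\Delta$. We can give each regular point $p$ one of $n^{O(1+(m-n)/w)}$ \emph{profiles} and a function $\nu_p:\{0,\dots,m\}\to\mathbb Z$ so that the following hold.
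\begin{itemize}
\item[1.] $\|\nu_p-\pi_p\|\le3w$.
\item[2.] If $p,q$ have the same profile, then $\|\nu_p-\nu_q\|\le\|\pi^*_p-\pi^*_q\|$.
\item[3.] If $p,q$ have the same profile, then $\|\pi^*_p-\pi^*_q\|\le\|\pi_p-\pi_q\|+6w$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a regular point $p$. The real line splits into finitely many intervals on which both $t_p$ and $t^*_p$ are constant. Pick one slope from each, and scan these slopes in increasing order. Mark the first one. Afterwards, mark a slope whenever some coordinate of $\delta_p$ differs by at least $w$ from its value at the last marked slope. The profile of $p$ is the list of its positions, in both atlases, at the marked slopes.

The sum of the coordinates of $\delta_p$ starts at $0$ and ends at $m-m^*$. By regularity it never exceeds $m-m^*+2\Delta$, and it grows by at least $w-\Delta\ge w/2$ from one mark to the next. So there are at most $3+2(m-n)/w$ marks, which gives the bound on the number of profiles.

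Given $0\le t\le m$, take the last marked slope at which $t_p\le t$, and let $(\delta_1,\delta_2)$ be the value of $\delta_p$ there. Let $t'$ be the element of $\{0,\dots,m^*\}$ nearest to $t-\delta_1-\delta_2$, and put
$$\nu_p(t)=\pi^*_p(t')+\delta_1.$$
Both $t'$ and $\delta_1$ depend only on $t$ and the profile, so statement 2 holds.

As $t_p$ is surjective, some scanned slope $\theta$, at or after this mark and before the next one, has $t_p(\theta)=t$. Each coordinate of $\delta_p(\theta)$ is within $w$ of the corresponding coordinate of $(\delta_1,\delta_2)$. Hence
$$|t^*_p(\theta)-t'|\le2w\quad\text{and}\quad|\pi_p(t)-\pi^*_p(t^*_p(\theta))-\delta_1|\le w,$$
and statement 1 follows.

Now exchange the two atlases in this construction, keeping the same marks. Each value of $\pi^*_p$ is then within $3w$ of a value of $\pi_p$ plus a constant, where the time and the constant are determined by the profile and the given time. This gives statement 3.
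\end{proof}

\begin{theorem}\label{second}
Let $\rho\ge(3I+1)R$ and $\rho'\ge7\rho/8$ be integers, with $n+800\rho\le3n$. Suppose that a subset of $P^*$ has an atlas of length $n+800\rho$ and reference multiplicity at most $M\le2^{L^3}$. After deleting at most $2^{n+1}$ points, it has an atlas of length $n+800\rho'$ and reference multiplicity at most $2^{O(L^{3/2})}M$. If $\rho\ge(3J+1)R$, this bound improves to $2^{O(L)}M$.
\end{theorem}
\begin{proof}
Delete the irregular points. By Lemma \ref{regular}, there are at most $2^n$ of them. Next apply Lemma \ref{profile} with $w=2\Delta$. The remaining points with a given path and a given profile are $R$-close for the reference paths and lie in distinct parts, so there are at most $M$ of them. By Lemma \ref{exceptional}, the number of remaining points with exceptional paths is at most
$$2^{L^3}n^{O(1+\rho/\Delta)}2^{n-800\rho}\le2^n,$$
where we used $\rho\ge\Delta\ge L^4$. Delete these points as well.

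Apply Lemma \ref{profile} again, now with $w=\lfloor\rho/3\rfloor\ge2\Delta$. This time there are $n^{O(1)}$ profiles, and the functions $\nu_p$ are guides. Apply Theorem \ref{partition} to each part, with these guides and with $r=R$. By Lemma \ref{chain} and Theorem \ref{cupcap}, each resulting short set has a labeling of any length at least $n+700\rho$. So the short sets form an atlas of length $n+800\rho'$.

Let $Y$ be $R$-close for the reference paths. Split it by old part and by profile into at most $n^{O(1)}M$ pieces. Each piece is $R$-close for the guides, so \eqref{two} bounds the number of short sets that it meets.
\end{proof}

We can now assemble the proof.

\begin{proof}[Proof of Theorem \ref{main}]
We show that the $n$-free set $P$ has at most $2^{n+O(L^2)}$ points. It is enough to do this for $P^*$.

Give $P^*$ an atlas with one part and length $n+800\rho$, where $\rho=\lceil n/800\rceil$. Apply Theorem \ref{second} repeatedly, with
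$$\rho'=\max\{\lceil7\rho/8\rceil,\ (3I+1)R\},$$
until $\rho=(3I+1)R$. Then apply it once more, with $\rho'=7\rho/8$. There are $O(L)$ steps, and only $O(\log L)$ of them have $\rho<(3J+1)R$. So the reference multiplicity is always at most
$$2^{O(L^2+L^{3/2}\log L)}=2^{O(L^2)}.$$
In particular, the hypothesis $M\le2^{L^3}$ holds at every step. Altogether we delete $O(L2^n)$ points, and the last atlas has length $n+Kr$ with $r=7R/8=84\Delta$.

Delete the irregular points of this atlas, of which there are at most $2^n$. Apply Lemma \ref{profile} with $w=2\Delta$. There are $n^{O(K)}$ profiles. Since $r+6w=R$, a set that is $r$-close for the paths of the atlas and has a single profile is $R$-close for the reference paths. Hence the atlas has $r$-multiplicity at most $2^{O(L^2)}$.

Finally, apply Theorem \ref{first} until $r<8$. We start from $r\le84L^5$, so only $O(\log L)$ steps are needed. They increase the multiplicity by a total factor of $2^{O(KL\log L)}=2^{O(L^2)}$, and they delete at most $2^{n+O(L^2)}$ points. The points that remain carry an atlas of length at most $n+7K$ in which each path is used at most $2^{O(L^2)}$ times. So there are at most $2^{n+O(L^2)}$ of them too.
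\end{proof}

\begin{corollary}
Every set of $N\ge4$ points in the plane, no three on a line, contains $\log N-O((\log\log N)^2)$ points in convex position.
\end{corollary}
\begin{proof}
Let $n-1$ be the largest size of a subset in convex position. Then $N<ES(n)$, so $\log N<n+C\log^2n$. If $n\le\log N$, this gives $n>\log N-C(\log\log N)^2$. If $n>\log N$, there is nothing to prove.
\end{proof}

\end{document}
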